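\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\widetilde{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cdim}{\operatorname{Confdim}}

\begin{document}

\title{The resistance gap for simply connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a gap theorem for the effective resistance on graphs whose
fundamental group is generated by cycles of bounded length. The least
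resistance between vertices at distance at least $n$ grows either
linearly or at most logarithmically in $n$. No symmetry, planarity or
degree bound is assumed. Apart from virtually cyclic groups, the
finitely presented groups with linear resistance are exactly the
hyperbolic groups of conformal dimension less than two. On graphs of
the above type, strongly recurrent sub-Gaussian heat kernel estimates
occur only for quasi-trees. We also show that, on any weighted graph
whose cycle space is spanned by cycles of bounded resistance diameter,
electrical influence decays exponentially in the resistance metric,
with absolute constants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A connected weighted graph carries the length metric $d$ and the free
effective resistance metric $r$. Georgakopoulos, Haeseler, Keller, Lenz
and Wojciechowski \cite{GHKLW} compare the two in their study of
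relatively compact graphs. They show that $r\le d$, with equality on
trees, and that $r$ is bounded precisely when all functions of finite
energy are bounded. Their examples show that $d$ cannot in general be
estimated by $r$. This raises the question of which estimates of $d$ by
$r$ can hold, and on which graphs.

The best such estimate is recorded by the \emph{resistance profile}
$$\Phi(n)=\inf\{r(x,y): d(x,y)\ge n\}.$$
It is bounded on $\Z^3$, logarithmic on $\Z^2$ and linear on trees.
Fractal graphs fill the range in between: every power $n^\zeta$ with
$0<\zeta<1$ occurs \cite{Bar,BCK}. Our main result is that the whole
range between logarithmic and linear growth disappears if the graph has
no large holes.

Call a graph \emph{$\ell$-simply connected}, $\ell\ge3$, if attaching a
disc to every cycle of length at most $\ell$ makes it simply connected.
Examples are the $1$-skeleta of simply connected simplicial complexes of
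any dimension and the Cayley graphs of finitely presented groups.

\begin{main}[The resistance gap]\label{A}
Let $X$ be an infinite, locally finite, $\ell$-simply connected graph
with unit weights. Then, exactly one of the following holds:
\begin{itemize}
\item[(i)] $d$ is not Gromov hyperbolic and
$\Phi(n)\le 30\,\ell\,(\log_2 n+32)$ for all $n\ge1$.
\item[(ii)] $d$ is Gromov hyperbolic and $\Phi$ is bounded.
\item[(iii)] $d$ is Gromov hyperbolic and $cd-1\le r\le d$ for some
$c>0$.
\end{itemize}
In particular, if $\Phi(n)/\log n$ is unbounded, then $\Phi$ grows
linearly.
\end{main}

For groups, we determine completely when the last case occurs. Here,
$\Cdim$ denotes the Ahlfors regular conformal dimension.

\begin{main}\label{B}
Let $G$ be an infinite, finitely presented group which is not virtually
cyclic. For any locally finite Cayley graph of $G$, the following
assertions are equivalent:
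\begin{itemize}
\item[(i)] $\limsup_{n\to\infty}\Phi(n)/\log n=\infty$.
\item[(ii)] $r\ge cd$ for some $c>0$.
\item[(iii)] $G$ is hyperbolic and $\Cdim\partial G<2$.
\end{itemize}
\end{main}

Theorem~\ref{A} also restricts random walks. Barlow \cite{Bar} showed
that sub-Gaussian heat kernel estimates occur for all volume and walk
dimensions with $2\le d_w\le d_f+1$. On $\ell$-simply connected graphs,
the entire range $d_f<d_w<d_f+1$ is excluded, and $d_w=d_f+1$ forces the
graph to be quasi-isometric to a tree (Corollary~\ref{c:heat}).

\medskip

The reason for the gap is that $r$ is negatively curved even when $d$ is
not. We prove this in a strong form and for the weighted, not
necessarily locally finite, graphs of \cite{GHKLW}. Let $v_{xy}$ be the
voltage of the unit current from $x$ to $y$.

\begin{main}\label{C}
Suppose that the cycle space of a connected weighted graph is spanned by
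cycles of $r$-diameter at most $s>0$. Then, $r$ is
$18\pi s$-hyperbolic. For all vertices $x,y,z,w$, we have
$$|v_{xy}(z)-v_{xy}(w)|\le 3\sqrt{r(x,y)\,r(z,w)}\;e^{-D/(625 s)},$$
where $D=r(x,z)-r(x,y)-r(z,w)$. Moreover, $e^{r/(1700 s)}$ satisfies
Ptolemy's inequality.
\end{main}

The paper has two parts. Sections~\ref{s:analysis} to~\ref{s:topology}
deal with general weighted graphs. There, we prove Theorem~\ref{C} and
locate the Gromov boundary of $r$ inside a canonical compactification.
Sections~\ref{s:geometry} to~\ref{s:probability} contain the proofs of
Theorems~\ref{A} and~\ref{B} and the probabilistic consequences.
Section~\ref{s:examples} discusses sharpness and what remains open.

\medskip

The closest earlier result that we know is due to Benjamini and
Georgakopoulos \cite{BG}. They show that triangulations, and more
generally large scale simply connected graphs, of uniform subquadratic
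volume growth are quasi-trees. Theorem~\ref{A} has no hypothesis on the
volume and, to our knowledge, is new even for Cayley graphs. Its form
recalls Gromov's gap between linear and quadratic isoperimetric
inequalities \cite{Gro}, and we use his tree approximation and
Cartan--Hadamard theorems. Theorem~\ref{B} relies on the description of
the conformal dimension by functions of finite $p$-energy in the work of
Bourdon and Kleiner \cite{BK}, which builds on Bourdon and Pajot
\cite{BP} and on a theorem of Keith and Kleiner, see \cite{Car}. The
Ptolemy inequality in Theorem~\ref{C} is the strong hyperbolicity of
Nica and \v{S}pakula \cite{NS}, who proved it for Green metrics on
hyperbolic groups. Classical ideas from analysis are credited where they
are used.

\section{The set up: Graphs, potentials and hyperbolic metrics}

This section fixes the notation and collects the elementary facts on
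voltages that we need.

\subsection{Weighted graphs}
A \emph{graph} over a countable set $X$ is a symmetric function
$b:X\times X\to[0,\infty)$ with zero diagonal and
$\sum_yb(x,y)<\infty$ for all $x$. There is no killing term. The
\emph{edges} are the pairs with $b(x,y)>0$, and all graphs are assumed
to be connected. An edge lying on no cycle is a \emph{bridge}. If $b$
takes only the values $0$ and $1$, we speak of \emph{unit weights} and
write $d$ for the graph distance. In this case, the graph is locally
finite.

For real functions on $X$, let
$$Q(f,g)=\frac12\sum_{p,q\in X}b(p,q)(f(p)-f(q))(g(p)-g(q))$$
and $Q(f)=\|f\|^2=Q(f,f)$. Let $\D$ be the space of functions with
$Q(f)<\infty$. Then, $\D/\R$ is a Hilbert space and the
\emph{resistance metric} is
$$r(x,y)=\sup\{|f(x)-f(y)|^2: Q(f)\le1\},$$
see \cite[Section~3]{GHKLW} and \cite{LP}. Its square root is the metric
$\varrho$ of \cite{GHKLW}.

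\begin{definition}
A graph has \emph{cycle scale} $s>0$ if every oriented cycle, viewed as
a $1$-chain, is a finite real linear combination of cycles whose vertex
sets have $r$-diameter at most $s$.
\end{definition}

In this case, $r(p,q)\le s$ for every edge $pq$ which is not a bridge.
An $\ell$-simply connected graph with unit weights has cycle scale
$\ell/4$ by Rayleigh monotonicity.

\subsection{Potentials}
Write
$$(x|y)_o=\tfrac12\bigl(r(o,x)+r(o,y)-r(x,y)\bigr)$$
for the Gromov product of $r$, and $(x|y)^d_o$ for that of $d$. The
\emph{potential} $v_{xy}$ with \emph{poles} $x,y$ is the element of $\D$
with $v_{xy}(y)=0$ and
$$Q(v_{xy},f)=f(x)-f(y),\qquad f\in\D.$$
Thus, $Q(v_{xy})=r(x,y)$. As $v_{xz}=v_{xy}-v_{zy}$ modulo constants,
polarization gives
\begin{equation}\label{e:green}
v_{xy}(z)=Q(v_{xy},v_{zy})=(x|z)_y.
\end{equation}

\begin{lemma}\label{l:potential}
Let $v=v_{xy}$ and $t\in\R$.

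{\rm(a)} The set $\{v>t\}$ is empty, or it is connected and contains
$x$. The set $\{v<t\}$ is empty, or it is connected and contains $y$. In
particular, $0\le v\le v(x)$.

{\rm(b)} For $a>0$, the function $u=((v-t)\vee0)\wedge a$ satisfies
$Q(u)\le a$.
\end{lemma}
\begin{proof}
(a) Suppose $W$ is a component of $\{v>t\}$ not containing $x$ and let
$g=(v-t)1_W$. On each edge, the increment of $g$ lies between $0$ and
that of $v$. Hence, $g\in\D$ and $Q(g)\le Q(v,g)=-g(y)\le0$. This is
impossible as $g$ is not constant. The second claim is symmetric.

(b) In the same way, $Q(u)\le Q(v,u)=u(x)-u(y)\le a$.
\end{proof}

\subsection{Hyperbolic metrics}
For vertices $x,y,z,w$, put
\begin{gather*}
S_1=r(x,y)+r(z,w),\qquad S_2=r(x,z)+r(y,w),\\
S_3=r(x,w)+r(y,z).
\end{gather*}
By \eqref{e:green},
\begin{equation}\label{e:sums}
v_{xy}(z)-v_{xy}(w)=\frac{S_3-S_2}2,\qquad
v_{xz}(y)-v_{xz}(w)=\frac{S_3-S_1}2.
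\end{equation}
Any four points can be labelled so that $S_1\le S_2\le S_3$. The metric
is \emph{$\delta$-hyperbolic} if $S_3\le S_2+2\delta$ always holds with
this labelling. Equivalently,
$$(x|y)_o\ge\min\{(x|z)_o,(z|y)_o\}-\delta$$
for all $o,x,y,z$. The same definition applies to any metric, geodesic
or not.

\section{Analysis: An area inequality and hyperbolicity}\label{s:analysis}

Here, we map the graph to the plane by two functions and compare
enclosed area with energy. This is a form of the classical length--area
method. A covering argument takes the place of bounds on degrees and
weights.

\begin{lemma}\label{l:area}
Let the graph have cycle scale $s$, let $u,u'\in\D$ and put $F=(u,u')$.
For a closed walk $\gamma$, let $F(\gamma)$ be the closed polygon through
the images of its vertices. The set of points around which $F(\gamma)$
has non-zero winding number has area at most $9\pi s\,(Q(u)+Q(u'))$.
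\end{lemma}
\begin{proof}
Write $\gamma$ as a finite linear combination of cycles $\gamma_i$ of
$r$-diameter at most $s$. Choose $x_i,y_i$ on $\gamma_i$ maximizing
$\lambda_i=|F(x_i)-F(y_i)|$. Then, $F(\gamma_i)$ lies in the closed disc
$B_i$ of radius $\lambda_i$ about $F(x_i)$. The winding number is linear
in the chain. Thus, the $B_i$ cover the set in question, up to finitely
many segments. By Vitali's covering lemma, there are pairwise disjoint
discs $B_i$, $i\in I$, such that its area is at most
$9\pi\sum_{i\in I}\lambda_i^2$.

For $i\in I$, let $g_i=(\lambda_i-|F-F(x_i)|)\vee0$. Since
$g_i(x_i)-g_i(y_i)=\lambda_i$ and $r(x_i,y_i)\le s$, we have
$\lambda_i^2\le sQ(g_i)$. At each vertex, at most one $g_i$ is non-zero.
If $g_i(p)>0$ and $g_j(q)>0$ with $i\ne j$, then disjointness of the
discs gives $g_i(p)+g_j(q)\le|F(p)-F(q)|$. As each $g_i$ is a
$1$-Lipschitz function of $F$, we obtain in all cases
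$$\sum_{i\in I}|g_i(p)-g_i(q)|^2\le|F(p)-F(q)|^2.$$
Hence, $\sum_{i\in I}Q(g_i)\le Q(u)+Q(u')$ and the lemma follows.
\end{proof}

\begin{proposition}\label{p:hyp}
If the graph has cycle scale $s$, then $r$ is $18\pi s$-hyperbolic.
\end{proposition}
\begin{proof}
Label four vertices so that $S_1\le S_2\le S_3$ and let
$0<a<(S_3-S_2)/2$. By \eqref{e:sums}, there are $t,t'$ with
$$v_{xy}(w)<t<t+a<v_{xy}(z),\qquad v_{xz}(w)<t'<t'+a<v_{xz}(y).$$
Put $u=((v_{xy}-t)\vee0)\wedge a$ and $u'=((v_{xz}-t')\vee0)\wedge a$.
Lemma~\ref{l:potential}(a) provides a path from $x$ to $z$ in $\{u=a\}$,
one from $z$ to $w$ in $\{u'=0\}$, one from $w$ to $y$ in $\{u=0\}$ and
one from $y$ to $x$ in $\{u'=a\}$. The map $(u,u')$ sends these paths to
the four consecutive sides of $[0,a]^2$. So their concatenation winds
once around each interior point of this square. By Lemma~\ref{l:area}
and Lemma~\ref{l:potential}(b), we get $a^2\le 18\pi sa$. Now let $a$
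tend to $(S_3-S_2)/2$.
\end{proof}

\section{Operator theory: Projections and exponential decay}

Hyperbolicity says that $S_3-S_2$ is bounded. In this section, we show
that, for a resistance metric, such a bound improves itself to
exponential decay. We assume the following for some $\delta>0$.
\begin{itemize}
\item[$(H)$] The metric $r$ is $\delta$-hyperbolic and
$r(p,q)\le\delta$ for every edge $pq$ which is not a bridge.
\end{itemize}
By Proposition~\ref{p:hyp}, cycle scale $s$ implies $(H)$ with
$\delta=18\pi s$.

Fix a potential $U=v_{xz}$. Let $H_t^-$ and $H_t^+$ be the closed
subspaces of $\D/\R$ spanned by the potentials with both poles in
$\{U\le t\}$ and in $\{U\ge t\}$, respectively. Their orthogonal
complements consist of the functions which are constant on these sets.
Let $P_t^-$ and $P_t^+$ be the orthogonal projections onto $H_t^-$ and
$H_t^+$.

\begin{theorem}\label{t:decay}
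Assume $(H)$ and let $\alpha<\beta$. For $f\in H_\alpha^-$ and
$g\in H_\beta^+$,
\begin{equation}\label{e:angle}
|Q(f,g)|\le 3\,e^{-(\beta-\alpha)/(11\delta)}\,\|f\|\,\|g\|.
\end{equation}
If $\beta-\alpha>14\delta$ and $f,g$ are potentials with poles in
$\{U\le\alpha\}$ and $\{U\ge\beta\}$, respectively, then
\begin{equation}\label{e:absolute}
|Q(f,g)|\le 15\,\delta\,e^{-(\beta-\alpha)/(11\delta)}.
\end{equation}
\end{theorem}
\begin{proof}
Suppose first that $U(p)<t<U(q)$ for a bridge $pq$ and some
$t\in(\alpha,\beta)$. By Lemma~\ref{l:potential}(a), the set
$\{U\le\alpha\}$ lies on the side of $p$ and $\{U\ge\beta\}$ lies on the
side of $q$. By the same lemma, a potential with both poles on one side
is constant on the other. Thus, $Q(f,g)=0$.

We may therefore assume that there is no such bridge. By
\eqref{e:green}, the function $U$ is $1$-Lipschitz for $r$. So, whenever
$\alpha\le t\le\beta-\delta$,
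\begin{equation}\label{e:edges}
\text{every edge lies in $\{U\le t+\delta\}$ or in $\{U\ge t\}$.}
\end{equation}
All levels in the following steps are taken in $[\alpha,\beta]$. Each
step has a mirror image, obtained by replacing $U$ with the potential
$v_{zx}=r(x,z)-U$.

\smallskip
\emph{Step 1. The projections $P^-_{t+\delta}$ and $P^+_t$ commute.}

By \eqref{e:edges}, a function constant on $\{U\le t+\delta\}$ is
orthogonal to a function constant on $\{U\ge t\}$. Hence,
$1-P^-_{t+\delta}$ and $1-P^+_t$ have orthogonal ranges. (This is the
Markov property of the Gaussian free field.)

\smallskip
\emph{Step 2. If $k\in H^-_t$ has oscillation at most $\omega$ on
$\{U\ge t\}$, then $\|P^+_{t+4\delta}k\|\le\omega/(2\sqrt{3\delta})$.}

This is a Caccioppoli inequality. Adding a constant, we can assume
$|k|\le\omega/2$ on $\{U\ge t\}$. Let $h$ be the truncation of $k$ to
$[-\omega/2,\omega/2]$ and let
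$$\eta=\Bigl(\frac{U-t-\delta}{3\delta}\vee0\Bigr)\wedge1.$$
Then, $Q(\eta)\le1/(3\delta)$ by Lemma~\ref{l:potential}(b). The
function $\eta^2h$ has finite energy and vanishes on $\{U\le t\}$, so
$Q(k,\eta^2h)=0$. By \eqref{e:edges}, we have $h=k$ at both ends of any
edge meeting $\{\eta>0\}$. Thus, $Q(h,\eta^2h)=0$. The identity
\begin{multline*}
(h(p)-h(q))\bigl((\eta^2h)(p)-(\eta^2h)(q)\bigr)\\
=\bigl((\eta h)(p)-(\eta h)(q)\bigr)^2-h(p)h(q)(\eta(p)-\eta(q))^2
\end{multline*}
now gives $Q(\eta h)\le\omega^2Q(\eta)/4$. As $\eta h=k$ on
$\{U\ge t+4\delta\}$, we have $P^+_{t+4\delta}k=P^+_{t+4\delta}(\eta h)$
and the claim follows.

\smallskip
\emph{Step 3. If $U(p),U(q)\le t$, then
$\|P^+_{t+6\delta}v_{pq}\|\le2\sqrt{\delta/3}$.}

Recall that $U=(x|\cdot)_z$ and let $U(p')\ge t+2\delta$. Hyperbolicity
gives
$$(p|p')_z\ge U(p)-\delta,\qquad
U(p)\ge\min\{U(p'),(p|p')_z\}-\delta.$$
As $U(p')-\delta>U(p)$, we infer $|(p|p')_z-U(p)|\le\delta$. The same
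holds with $q$ in place of $p$. Up to a constant,
$v_{pq}=(p|\cdot)_z-(q|\cdot)_z$. So $v_{pq}$ has oscillation at most
$4\delta$ on $\{U\ge t+2\delta\}$. Now apply Step~2 at the level
$t+2\delta$.

\smallskip
\emph{Step 4. If $k\in H^-_t$, then $\|P^+_{t+10\delta}k\|\le\|k\|/3$.}

For $p,q\in\{U\ge t+6\delta\}$, the mirror image of Step~3 gives
$$|k(p)-k(q)|=|Q(k,P^-_tv_{pq})|\le2\sqrt{\delta/3}\,\|k\|.$$
Apply Step~2 at the level $t+6\delta$.

\smallskip
To conclude, let $t_j=\alpha+11j\delta$ and
$m=\lfloor(\beta-\alpha)/(11\delta)\rfloor$. Put $f_0=f$ and
$f_{j+1}=P^+_{t_j+10\delta}f_j$ for $j<m$. By Step~1 and induction,
$f_j\in H^-_{t_j}$. By Step~4, $\|f_m\|\le3^{-m}\|f\|$. All of these
projections fix $g$, so $Q(f,g)=Q(f_m,g)$. This proves \eqref{e:angle}.

For \eqref{e:absolute}, let $f'=P^+_{\alpha+6\delta}f$ and
$g'=P^-_{\beta-6\delta}g$. By Step~1, $f'\in H^-_{\alpha+7\delta}$ and
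$g'\in H^+_{\beta-7\delta}$. Hence, $Q(f,g)=Q(f',g)=Q(f',g')$. By
Step~3, $\|f'\|\|g'\|\le4\delta/3$. Now use \eqref{e:angle} and
$4e^{14/11}<15$.
\end{proof}

\begin{corollary}[Ptolemy's inequality]\label{c:ptolemy}
Assume $(H)$ and let $0<\eps\le1/(15\delta)$. Then, any four vertices
satisfy
$$e^{\eps S_3/2}\le e^{\eps S_2/2}+e^{\eps S_1/2}.$$
\end{corollary}
\begin{proof}
We can assume $S_1\le S_2\le S_3$. Let $a=(S_3-S_2)/2$ and
$L=(S_3-S_1)/2$. We claim that $a\le15\delta e^{-L/(11\delta)}$. For
$L\le14\delta$, this follows from $a\le\delta$. For $L>14\delta$, it
follows from \eqref{e:sums} and \eqref{e:absolute} with $U=v_{xz}$,
$\alpha=U(w)$, $\beta=U(y)$, $f=v_{zw}$ and $g=v_{xy}$. Therefore,
$$1-e^{-\eps a}\le\eps a\le e^{-L/(11\delta)}\le e^{-\eps L},$$
which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Proposition~\ref{p:hyp}, $(H)$ holds with $\delta=18\pi s$. Note that
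$11\delta<625s$ and $15\delta<850s$. The last claim is then
Corollary~\ref{c:ptolemy}. If $D\le0$, the decay estimate follows from
the Cauchy--Schwarz inequality. If $D>0$, the triangle inequality gives
$(S_3-S_1)/2\ge D$, and we apply \eqref{e:angle} with
$U,\alpha,\beta,f,g$ as in the previous proof.
\end{proof}

\section{Topology: The boundary of the resistance metric}\label{s:topology}

We now identify the Gromov boundary of $(X,r)$ in terms of potentials.
Assume $(H)$, fix $o\in X$ and put $\eps=1/(15\delta)$. Let
$$g_x=v_{xo}=(x|\cdot)_o,\qquad \sigma(x,y)=e^{-\eps(x|y)_o}.$$
Corollary~\ref{c:ptolemy} for the vertices $o,x,y,z$ says that
\begin{equation}\label{e:triangle}
\sigma(x,y)\le\sigma(x,z)+\sigma(z,y).
\end{equation}
The Gromov boundary $\partial_rX$ consists of the sequences $(x_n)$ with
$\sigma(x_n,x_m)\to0$, where $(x_n)$ and $(y_n)$ are identified if
$\sigma(x_n,y_n)\to0$. By \eqref{e:triangle}, the function $\sigma$
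extends to $X\cup\partial_rX$ by taking limits, and it is a metric on
$\partial_rX$. Convergence to $\xi\in\partial_rX$ in the usual topology
means that $\sigma(\cdot,\xi)\to0$.

Let $\mathcal M$ be the closure of $\{g_x:x\in X\}$ under pointwise
convergence. It is compact and metrizable as $0\le g_x(y)\le r(o,y)$.
This is the Kuramochi compactification, the analogue of the Martin
compactification for Neumann boundary conditions, compare \cite{MY}.

\begin{theorem}\label{t:boundary}
Assume $(H)$. Then, $g_\xi=-\eps^{-1}\log\sigma(\xi,\cdot)$ defines a
homeomorphism $\xi\mapsto g_\xi$ from $\partial_rX$ onto the set of
unbounded functions in $\mathcal M$. The functions $g_y$, $y\in X$,
extend continuously to $X\cup\partial_rX$ and separate the points of
$\partial_rX$.
\end{theorem}
\begin{proof}
If $(x_n)$ represents $\xi$, then $g_{x_n}\to g_\xi$ pointwise and
$g_\xi(x_n)\to\infty$. Conversely, suppose that $g_{x_n}$ tends to an
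unbounded function $g$. By \eqref{e:triangle},
$\limsup_{n,m}\sigma(x_n,x_m)\le2e^{-\eps g(y)}$ for every $y$. So
$(x_n)$ represents a boundary point $\xi$, and $g=g_\xi$. Next,
$$|e^{-\eps g_\xi(y)}-e^{-\eps g_\zeta(y)}|\le\sigma(\xi,\zeta)
\le e^{-\eps g_\xi(y)}+e^{-\eps g_\zeta(y)}.$$
The first inequality shows that the map is continuous. Choosing $y$ with
$g_\xi(y)$ large in the second shows that it is injective with
continuous inverse. Finally, $g_y(\xi):=g_\xi(y)$ is the required
extension of $g_y$.
\end{proof}

\section{Geometry: The gap theorem}\label{s:geometry}

In this section, $X$ is an infinite graph with unit weights, so that
$r\le d$. We prove two separate statements. Superlogarithmic resistance
makes $d$ hyperbolic, and hyperbolicity of $d$ makes $r$ almost additive
along geodesics.

\subsection{From resistance to hyperbolicity of $d$}
We use two theorems of Gromov \cite{Gro} in the following forms.

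\smallskip
\emph{Tree approximation} \cite[Chapter~2, Theorem~12]{GH}. Let
$(F,\rho)$ be a $\delta$-hyperbolic metric space with at most $2^k+2$
points. Then, there is a map $\psi$ from $F$ to a metric tree $T$ with
$\rho(p,q)-2k\delta\le d_T(\psi(p),\psi(q))\le\rho(p,q)$.

\smallskip
\emph{Cartan--Hadamard theorem} \cite[Theorem~A.1]{Cou}. Let
$R>10^7\Delta$. Suppose that all balls of radius $R$ in a length space
are $\Delta$-hyperbolic and that its fundamental group is normally
generated by loops of diameter at most $10^{-5}R$. Then, the space is
$300\Delta$-hyperbolic.

\begin{proposition}\label{p:bootstrap}
Let $X$ be $\ell$-simply connected. If
$\Phi(n)>30\ell(\log_2n+32)$ for a single integer $n\ge1$, then $d$ is
$600n$-hyperbolic.
\end{proposition}
\begin{proof}
As $\Phi(n)\le n$, we have $n\ge\ell$. By Proposition~\ref{p:hyp}, the
metric $r$ is $\delta$-hyperbolic with $\delta=15\ell$. Let $R=10^8n$
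and $k=\lceil\log_2n\rceil+30$. Then, $8R+4\le2^k$ and
$1+2k\delta<\Phi(n)$.

Consider vertices $x,y,z,w$ at mutual distance at most $2R+1$. Choose
geodesics $[x,y]$, $[y,w]$, $[w,z]$, $[z,x]$ for $d$. They contain at
most $2^k$ vertices. Apply tree approximation to these vertices with the
metric $r$, and join the images of consecutive vertices by segments.
These segments have length at most $1$. The four sides thus give
subtrees $T_1,\dots,T_4$, and cyclically consecutive ones intersect. If
$T_1$ and $T_3$ are disjoint, then both $T_2$ and $T_4$ contain the
shortest arc between them. So two opposite subtrees intersect in any
case. Hence, there are vertices $p,q$ on opposite sides with
$$r(p,q)\le1+2k\delta<\Phi(n),$$
which forces $d(p,q)<n$. If $p\in[x,z]$ and $q\in[y,w]$, the triangle
inequality gives
$$d(x,w)+d(y,z)\le d(x,z)+d(y,w)+2n.$$
For the other pair of sides, we get the bound $d(x,y)+d(z,w)+2n$. As the
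labelling was arbitrary, the four vertices satisfy the hyperbolicity
condition for $d$ with constant $n$.

Now regard the edges as intervals of length one. Moving four points to
nearest vertices changes each of the three sums by at most $2$. So all
balls of radius $R$ are $(n+2)$-hyperbolic and, thus, $2n$-hyperbolic.
As $\ell\le10^{-5}R$, the Cartan--Hadamard theorem applies with
$\Delta=2n$.
\end{proof}

\subsection{Additivity along geodesics}
The results of this subsection do not use simple connectivity. The first
is a discrete form of Frostman's lemma for connected sets.

\begin{lemma}\label{l:frostman}
Let $d$ be $\Delta$-hyperbolic, $\Delta\ge1$, and put
$\kappa=(\log 2)/\Delta$. Let $z$ lie on a geodesic between distinct
vertices $x$ and $y$. On any path from $x$ to $y$, there is a random
vertex $p$ such that, for an independent copy $p'$ and all $k\ge0$,
$$\mathbb P\bigl[(p|p')^d_z\ge k\bigr]\le24\,e^{-\kappa k}.$$
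\end{lemma}
\begin{proof}
Let $\theta(a,a')=e^{-\kappa(a|a')^d_z}$ for $a\ne a'$ and
$\theta(a,a)=0$. Hyperbolicity gives
$\theta(a,a'')\le2\max\{\theta(a,a'),\theta(a',a'')\}$. By Frink's lemma
\cite{Fri}, there is a metric $\rho$ with $\theta/4\le\rho\le\theta$. As
$(x|y)^d_z=0$, we have $\rho(x,y)\ge1/4$.

Let $\tau$ be uniform on $(0,1/4]$ and let $p$ be the first vertex of
the path with $\rho(x,p)\ge\tau$. Define $p'$ from an independent copy
$\tau'$. The predecessor $p^-$ of $p$ satisfies $\rho(x,p^-)<\tau$ and
$$(p^-|p)^d_z\ge d(z,p)-1\ge(p|p')^d_z-1.$$
Therefore,
$$\tau'\le\rho(x,p^-)+\rho(p^-,p)+\rho(p,p')
\le\tau+3e^{-\kappa(p|p')^d_z}.$$
By symmetry, $(p|p')^d_z\ge k$ implies $|\tau-\tau'|\le3e^{-\kappa k}$.
This event has probability at most $24e^{-\kappa k}$.
\end{proof}

\begin{proposition}\label{p:additive}
Let $d$ be $\Delta$-hyperbolic, $\Delta\ge1$. If $z$ lies on a geodesic
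from $x$ to $y$, then $(x|y)_z\le35\Delta$, that is,
$$r(x,y)\ge r(x,z)+r(z,y)-70\Delta.$$
\end{proposition}
\begin{proof}
We can assume $x\ne y$. Let $0<t<(x|y)_z=v_{xz}(y)$. By
Lemma~\ref{l:potential}, the function $h=v_{xz}\wedge t$ has $Q(h)\le t$,
vanishes at $z$ and equals $t$ on a path from $x$ to $y$. Take $p,p'$ on
this path as in Lemma~\ref{l:frostman}. Fix a geodesic from $z$ to each
vertex and let $\mu(e)$ be the probability that the one to $p$ uses the
edge $e$. If the geodesics to $p$ and $p'$ share $k$ edges, then
$(p|p')^d_z\ge k$. The expected number of shared edges is, therefore,
$$\sum_e\mu(e)^2\le\sum_{k\ge1}24e^{-\kappa k}\le24/\kappa\le35\Delta.$$
Write $|\nabla h|(e)$ for the absolute increment of $h$ along $e$. Then,
$$t=\mathbb E[h(p)-h(z)]\le\sum_e\mu(e)\,|\nabla h|(e)
\le\sqrt{35\Delta\,t}.$$
Hence, $t\le35\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
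The three cases exclude each other. If $d$ is not hyperbolic, then (i)
holds by Proposition~\ref{p:bootstrap}. Suppose that $d$ is
$\Delta$-hyperbolic, $\Delta\ge1$, and that $\Phi$ is unbounded. Choose
$N$ with $\Phi(N)\ge70\Delta+1$. If $m=\lfloor d(x,y)/N\rfloor\ge1$, cut
a geodesic from $x$ to $y$ into $m$ pieces of length at least $N$.
Applying Proposition~\ref{p:additive} at each cut, we find
$$r(x,y)\ge m\Phi(N)-70\Delta(m-1)\ge m.$$
So (iii) holds with $c=1/N$.
\end{proof}

\begin{corollary}\label{c:tree}
Let $X$ be $\ell$-simply connected and suppose that its $d$-balls
satisfy $\sup_z\log|B(z,k)|=o(k)$. Then, $\Phi(n)=O(\log n)$ or $X$ is
quasi-isometric to a tree.
\end{corollary}
\begin{proof}
If $\Phi(n)/\log n$ is unbounded, then $d$ is hyperbolic. Let $z$ lie on
a geodesic from $x$ to $y$ and suppose that some path from $x$ to $y$
avoids $B(z,k)$. Take $p,p'$ on this path as in Lemma~\ref{l:frostman}
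and fix geodesics from $z$ as above. By the Cauchy--Schwarz inequality,
those to $p$ and $p'$ have the same vertex at distance $k$ from $z$ with
probability at least $1/|B(z,k)|$. In this event, $(p|p')^d_z\ge k$.
Thus, $|B(z,k)|\ge e^{\kappa k}/24$, which bounds $k$ uniformly. So every
path from $x$ to $y$ passes within a fixed distance of every point of a
geodesic between them. By Manning's bottleneck criterion
\cite[Theorem~4.6]{Man}, this implies that $X$ is quasi-isometric to a
tree.
\end{proof}

\section{Groups: Linear resistance and conformal dimension}

This section contains the proof of Theorem~\ref{B}. Let $X$ be a Cayley
graph of $G$ with identity $o$. It has bounded degree and is
$\ell$-simply connected for some $\ell$. Hence, $(H)$ holds.

We use the following result from \cite{BK}. For a non-elementary
hyperbolic group, $\Cdim\partial G$ is the infimum of those $p\ge1$ for
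which the continuous functions $f$ on $X\cup\partial G$ with
$\sum_e|\nabla f|(e)^p<\infty$ separate the points of $\partial G$.

To obtain a strict inequality, we have to get below the exponent $2$.
This is done by Widman's hole filling technique.

\begin{lemma}\label{l:holefilling}
If $r\ge cd$ for some $c>0$, then there is $p<2$ such that
$\sum_e|\nabla g_y|(e)^p<\infty$ for all $y\in X$.
\end{lemma}
\begin{proof}
By Theorem~\ref{A}, the metric $d$ is hyperbolic. Let $C_0=35\Delta$ be
the constant of Proposition~\ref{p:additive}. Put $f=g_y$ and
$X_t=\{x:r(o,x)>t\}$, and let $E(t)$ be the energy of $f$ on the edges
meeting $X_t$. The constants $K$ and $C$ below depend neither on $y$ nor
on $t$.

Let $t\ge r(o,y)+1$ and consider the finite set
$A=X_{t-1}\setminus X_t$. For $a\in A$, put
$$w_a=\bigl((g_a-t+C_0+2)\vee0\bigr)\wedge1.$$
Then, $Q(w_a)\le1$ and $w_a(a)=1$. For $x\in X_t$, a geodesic from $o$
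to $x$ contains some $a\in A$, and
$$g_a(x)=r(o,a)-(o|x)_a\ge t-1-C_0.$$
So $\sum_aw_a\ge1$ on $X_t$. If $w_a(x)>0$ and $w_{a'}(x')>0$ with
$d(x,x')\le1$, then $(a|a')_o\ge t-C_0-3-\delta$ by hyperbolicity of $r$.
Thus, $r(a,a')\le2(C_0+3+\delta)$, and so $d(a,a')\le K$ for a constant
$K$.

Define $h=\sum_af(a)w_a/\sum_aw_a$ on $X_t$ and $h=f$ elsewhere. Let
$\omega_a$ be the oscillation of $f$ on $B(a,K)$. Consider an edge $xx'$
with $x\in X_t$. If $x'\notin X_t$, then $x'\in A$ and
$|h(x)-h(x')|\le\omega_{x'}$. If $x'\in X_t$, then
\begin{align*}
|h(x)-h(x')|
&=\frac{\bigl|\sum_a(f(a)-h(x'))(w_a(x)-w_a(x'))\bigr|}{\sum_aw_a(x)}\\
&\le\sum_a\omega_a\,|w_a(x)-w_a(x')|,
\end{align*}
and the number of non-zero terms is at most $|B(o,K)|$. So the energy of
$h$ on the edges meeting $X_t$ is at most a constant times
$\sum_a\omega_a^2$. Each $\omega_a^2$ is at most a constant times the
energy of $f$ in $B(a,K)$, and these balls have bounded overlap.

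Since $h-f$ vanishes at $o$ and $y$, we have $Q(f,h-f)=0$ and, hence,
$Q(f)\le Q(h)$. Altogether,
$$E(t+K)\le E(t)\le C\bigl(E(t-K-1)-E(t+K)\bigr).$$
Thus, $E(t+K)\le\frac{C}{C+1}E(t-K-1)$ and $E$ decays exponentially. As
$r\ge cd$, the energy of $f$ on the edges at $d$-distance $n$ from $o$ is
$O(e^{-c_1n})$, with $c_1>0$ independent of $y$. There are
$O(e^{c_2n})$ such edges. By H\"older's inequality, the sum of
$|\nabla f|^p$ over them is $O(e^{(1-p/2)c_2n-pc_1n/2})$. This is
summable for $p<2$ close to $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
(i)$\Longleftrightarrow$(ii): This follows from Theorem~\ref{A}, since
the resistance between distinct vertices is at least the inverse of the
degree.

\smallskip
(ii)$\Longrightarrow$(iii): By Theorem~\ref{A}, the group is hyperbolic.
Given $x,y$, choose a vertex $m$ within bounded distance of all three
sides of a geodesic triangle with corners $o,x,y$. Then,
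$(x|y)^d_o=d(o,m)+O(1)$, while Proposition~\ref{p:additive} gives
$(x|y)_o=r(o,m)+O(1)$. So one Gromov product tends to infinity exactly
when the other does. Hence, $X\cup\partial_rX=X\cup\partial G$ as
topological spaces. By Theorem~\ref{t:boundary}, the functions $g_y$ are
continuous on this space and separate the points of $\partial G$. By
Lemma~\ref{l:holefilling}, we obtain $\Cdim\partial G<2$.

\smallskip
(iii)$\Longrightarrow$(i): By Theorem~\ref{A}, it suffices to show that
$\Phi$ is unbounded. Since $\ell^p\subseteq\ell^2$ for $p\le2$, the
continuous functions of finite energy separate the points of
$\partial G$.

Consider the pairs $(x,y)$ such that $o$ lies on a geodesic from $x$ to
$y$ at distance at least $N$ from both ends. Let $Z_N$ be the closure of
the set of these pairs in $(X\cup\partial G)^2$. The $Z_N$ are compact
and decreasing, and their intersection consists of pairs of distinct
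boundary points. By compactness, there are $N$ and $f_1,\dots,f_m\in\D$
such that every $(x,y)\in Z_N$ satisfies $|f_i(x)-f_i(y)|>1$ for some
$i$.

Now let $x,y\in X$ be arbitrary and write $zf=f(z^{-1}\,\cdot\,)$ for
$z\in G$. There is a single $f=f_i$ such that $|zf(x)-zf(y)|>1$ for at
least $(d(x,y)-2N)/m$ vertices $z$ of a geodesic from $x$ to $y$. As
$|\nabla f|$ is square summable, $Q(zf,z'f)\to0$ for $d(z,z')\to\infty$.
Fix $k$. If $d(x,y)$ is large enough, we can select $k$ of these
vertices such that $|Q(zf,z'f)|\le1/k$ for any two of them. A signed sum
$h$ of the corresponding translates then has $h(x)-h(y)>k$ and
$Q(h)\le k(Q(f)+1)$. Thus, $r(x,y)\ge k/(1+\max_iQ(f_i))$, and $\Phi$ is
unbounded.
\end{proof}

\section{Probability: Heat kernels and spanning forests}\label{s:probability}

We record one probabilistic consequence of Theorem~\ref{A} and one of
Theorem~\ref{C}.

Let $X$ have unit weights and suppose that $|B(x,n)|\asymp n^{d_f}$
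uniformly in $x$ and $n\ge1$. Let $p_n$ be the transition probabilities
of the simple random walk. \emph{Sub-Gaussian estimates with walk
dimension $d_w$} hold if, for $n\ge\max\{1,d(x,y)\}$, expressions of the
form
$$C\,n^{-d_f/d_w}\exp\Bigl(-c\,\bigl(d(x,y)^{d_w}/n\bigr)^{1/(d_w-1)}\Bigr)$$
bound $p_n(x,y)$ from above and $p_n(x,y)+p_{n+1}(x,y)$ from below. The
case $d_w>d_f$ is called \emph{strongly recurrent}. In this case, the
estimates imply $r\asymp d^{\,d_w-d_f}$ by a theorem of Barlow, Coulhon
and Kumagai \cite{BCK}.

\begin{corollary}\label{c:heat}
Let $X$ be $\ell$-simply connected and satisfy sub-Gaussian estimates
with $d_w>d_f$. Then, $d_w=d_f+1$ and $X$ is quasi-isometric to a tree.
\end{corollary}
\begin{proof}
We have $\Phi(n)\asymp n^{d_w-d_f}$, which is not $O(\log n)$. Apply
Theorem~\ref{A} and Corollary~\ref{c:tree}.
\end{proof}

\begin{corollary}
Let $\mathcal F$ be the free uniform spanning forest of a locally finite
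weighted graph with cycle scale $s$. For distinct edges $e=xy$ and
$e'=zw$, and with $D$ as in Theorem~\ref{C},
$$0\le1-\frac{\mathbb P[e,e'\in\mathcal F]}
{\mathbb P[e\in\mathcal F]\,\mathbb P[e'\in\mathcal F]}
\le9\exp\Bigl(-\frac{2D}{625s}\Bigr).$$
\end{corollary}
\begin{proof}
By the transfer current theorem, see \cite{BLPS}, we have
$\mathbb P[e\in\mathcal F]=b(x,y)r(x,y)$, and the covariance of the two
events is $-b(x,y)b(z,w)\,Q(v_{xy},v_{zw})^2$. Now use Theorem~\ref{C}.
\end{proof}

\section{Examples and outlook}\label{s:examples}

We close with examples showing that the results are sharp in order, and
with two open questions.

\subsection{Examples}

\begin{example}[The cases of Theorem~\ref{A}]
On $\Z^2$, we have $\Phi(n)\asymp\log n$, so the logarithm in case (i)
cannot be improved. The graph $\Z^3$ belongs to case (i) and has bounded
profile. By Theorem~\ref{B}, the fundamental groups of closed hyperbolic
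$3$-manifolds belong to case (ii) and those of closed hyperbolic surfaces
to case (iii).
\end{example}

\begin{example}[Large holes]
On the Sierpi\'nski gasket graph, $\Phi(n)\asymp n^{\log(5/3)/\log2}$.
Thus, Theorem~\ref{A} fails without simple connectivity, even for planar
graphs of bounded degree.
\end{example}

\begin{example}[Sharpness of Theorem~\ref{C}]
A cycle with $4n$ edges has cycle scale $s=n$. Four equally spaced
vertices give $S_3-S_2=n/2$. So the hyperbolicity constant must be
proportional to $s$. On $\Z^2$, two edges at distance $n$ on a
coordinate axis satisfy $|v_{xy}(z)-v_{xy}(w)|\asymp n^{-2}$, while
$D\sim\pi^{-1}\log n$. So the decay cannot be faster than exponential.
We have not tried to optimize the numerical constants.
\end{example}

\subsection{Open problems}
Theorem~\ref{A} gives no lower bound in case (i). For groups, one might
expect a second gap, which we have not been able to prove.

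\begin{problem}
If the resistance profile of a finitely presented group is unbounded, is
it at least $c\log n$ for some $c>0$?
\end{problem}

Finite cycle scale is sufficient for hyperbolicity of $r$, but we have
no necessary and sufficient condition in terms of cycles.

\begin{problem}
Describe geometrically the graphs which satisfy $(H)$.
\end{problem}

\begin{thebibliography}{99}

\bibitem{Bar} M. T. Barlow, Which values of the volume growth and escape
time exponent are possible for a graph?, Rev. Mat. Iberoamericana
\textbf{20} (2004), 1--31.

\bibitem{BCK} M. T. Barlow, T. Coulhon, T. Kumagai, Characterization of
sub-Gaussian heat kernel estimates on strongly recurrent graphs, Comm.
Pure Appl. Math. \textbf{58} (2005), 1642--1677.

\bibitem{BG} I. Benjamini, A. Georgakopoulos, Triangulations of uniform
subquadratic growth are quasi-trees, arXiv:2106.06443.

\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres, O. Schramm, Uniform
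spanning forests, Ann. Probab. \textbf{29} (2001), 1--65.

\bibitem{BK} M. Bourdon, B. Kleiner, Some applications of
$\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces, Groups
Geom. Dyn. \textbf{9} (2015), 435--478. arXiv:1203.1233.

\bibitem{BP} M. Bourdon, H. Pajot, Cohomologie $\ell_p$ et espaces de
Besov, J. Reine Angew. Math. \textbf{558} (2003), 85--108.

\bibitem{Car} M. Carrasco Piaggio, On the conformal gauge of a compact
metric space, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013),
495--548.

\bibitem{Cou} R. Coulon, Small cancellation theory and Burnside problem,
arXiv:1302.6933.

\bibitem{Fri} A. H. Frink, Distance functions and the metrization
problem, Bull. Amer. Math. Soc. \textbf{43} (1937), 133--142.

\bibitem{GHKLW} A. Georgakopoulos, S. Haeseler, M. Keller, D. Lenz,
R. K. Wojciechowski, Graphs of finite measure, J. Math. Pures Appl.
\textbf{103} (2015), 1093--1131. arXiv:1309.3501.

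\bibitem{GH} \'E. Ghys, P. de la Harpe (eds.), Sur les groupes
hyperboliques d'apr\`es Mikhael Gromov, Progress in Mathematics,
vol.~83, Birkh\"auser, Boston, 1990.

\bibitem{Gro} M. Gromov, Hyperbolic groups, in: Essays in group theory,
Math. Sci. Res. Inst. Publ., vol.~8, Springer, New York, 1987, 75--263.

\bibitem{LP} R. Lyons, Y. Peres, Probability on trees and networks,
Cambridge University Press, New York, 2016.

\bibitem{Man} J. F. Manning, Geometry of pseudocharacters, Geom. Topol.
\textbf{9} (2005), 1147--1185.

\bibitem{MY} A. Murakami, M. Yamasaki, An introduction of Kuramochi
boundary of an infinite network, Mem. Fac. Sci. Eng. Shimane Univ.
Ser.~B \textbf{30} (1997), 57--89.

\bibitem{NS} B. Nica, J. \v{S}pakula, Strong hyperbolicity, Groups Geom.
Dyn. \textbf{10} (2016), 951--964.

\end{thebibliography}
\end{document}
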